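# Dirichlet process Gaussian mixtures learn their mixing measure; Pitman–Yor mixtures do not

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the location–scale Gaussian mixture with a Dirichlet process prior, every component has its own mean and covariance. The mixing measure of this model is not identifiable over the support of the prior. Even with a shared covariance, the known Wasserstein rates for infinite mixing measures are logarithmic. We prove that the posterior nevertheless recovers almost every mixing measure drawn from the prior. In dimension $d\ge2$ the rate is $n^{-1/2}\exp\{(\log n)^{1/d+o(1)}\}$, and no procedure improves the exponent $1/d$. For $d=1$ the error is at most $\exp\{-(\log n)^{1-o(1)}\}$, and a nearly parametric rate is impossible. Under a Pitman–Yor prior with any positive discount, every procedure is inconsistent at almost every mixing measure.

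## 1. Introduction and results

Fix $d\ge1$. We index $N(\mu,\Sigma)$ by its natural parameter
$$\theta=(b,A)=(\Sigma^{-1}\mu,\Sigma^{-1})\in\Theta\subset\mathbb R^D,\qquad D=d+d(d+1)/2,$$
and write $f_\theta$ for its density. For a finite signed measure $G$ on $\Theta$, let $p_G=\int f_\theta\,G(d\theta)$, and let $F_G$ be the distribution function of $p_G$. The Wasserstein distance $W_1$ uses the ground metric $|\mu-\mu'|+\|\Sigma-\Sigma'\|$, where $\|\cdot\|$ is the operator norm. We observe $X_1,\dots,X_n$ i.i.d. from $p_{G_0}$ and want to recover $G_0$.

The priors $\Pi$ we consider are laws of
$$G=\sum_{j\ge1}w_j\delta_{\theta_j},\qquad w_j=V_j\prod_{l<j}(1-V_l),\qquad V_j\sim\mathrm{Beta}(1-\sigma,\alpha+j\sigma),\qquad\theta_j\sim H,$$
with all $V_j,\theta_j$ independent. The Dirichlet process has $\sigma=0$ and $\alpha>0$. The Pitman–Yor process has $0<\sigma<1$ and $\alpha>-\sigma$.

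### Previous results

- For Dirichlet process location mixtures with known covariance, Nguyen [1] proved the Wasserstein rate $(\log n)^{-1/2}$. Logarithmic rates are unavoidable in the worst case [2].
- Bariletto, Le, Rinaldo and Ho [3] allowed one unknown covariance shared by all components. They obtained $(\log\log n)^{-1/2}$ in general and a logarithmic rate in the isotropic case. They left component-specific covariances open.
- Faster rates are known for restricted targets. Ascolani [4] obtains $n^{-1/2+\delta}$ when the truth is a *finite location* mixture. T. Nguyen, Le, Bariletto and Ho [5] obtain the minimax rate $\exp(-c\log n/\log\log n)$ for *local features* of a location mixture, such as the mass of an isolated atom.
- With component-specific covariances, identifiability fails as soon as the parameter set has interior [6, 7, 8]. N. Nguyen and X. Nguyen [8] characterize identifiable compact parameter sets for $d=1$. These include countable compact sets. They do not include the support of a Dirichlet process draw when $H$ has a positive density, since the atoms are then dense.

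To my knowledge, not even consistency was known for the mixing measure of the location–scale Dirichlet process mixture.

### New results

We use the following assumption on the base measure.

**(H)** $H$ has a bounded Lebesgue density in $\theta$. Under $H$, the variable $\|A\|+\mu^\top A\mu$ has moments of all orders, and $\|\Sigma\|$ has a moment of some positive order.

This covers bounded densities with compact support in $\Theta$. It also covers the conjugate normal–inverse-Wishart law with at least $d+2$ degrees of freedom. For $0<\delta<1$ put
$$r_n(\delta)=\begin{cases}n^{-1/2}\exp\{(\log n)^{1/d+\delta}\},&d\ge2,\\ \exp\{-(\log n)^{1-\delta}\},&d=1.\end{cases}$$

**Theorem A (Dirichlet process).** *Let $\sigma=0$ and $\alpha>0$, and assume (H).*

*(i) For $\Pi$-almost every $G_0$ and every $\delta\in(0,1)$,*
$$\Pi\big(W_1(G,G_0)>r_n(\delta)\mid X_1,\dots,X_n\big)\to0\qquad P_{G_0}^\infty\text{-almost surely.}$$

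*(ii) There is $c>0$ such that, if $G_0\sim\Pi$, every sequence of possibly randomized estimators satisfies*
$$\mathbb P\big(W_1(\hat G_n,G_0)\le n^{-1/2}\exp\{c(\log n)^{1/d}\}\big)\to0 .$$

For $d\ge2$ the optimal rate is therefore $n^{-1/2}\exp\{(\log n)^{1/d+o(1)}\}$, and the ordinary posterior attains it. For $d=1$, part (ii) rules out the rate $n^{-1/2+c}$.

**Theorem B (Pitman–Yor process).** *Let $0<\sigma<1$, and let $H$ have a density that is bounded below by a positive constant on some ball. Every Borel set of mixing measures on which $G\mapsto p_G$ is injective has $\Pi$-probability zero. Hence the posterior, and any sequence of estimators, is inconsistent for the weak topology at $\Pi$-almost every $G_0$.*

Theorem A rests on a deterministic inequality. Let $0<\eta\le1/(3D+6)$ and $s,K\in\mathbb N$. Call a set $S\subset\Theta$ of at most $K$ points *$(K,\eta,s)$-regular* if:

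- **(R1)** every point satisfies $\|A\|+\mu^\top A\mu\le K^\eta$ and $\|\Sigma\|\le K^s$;
- **(R2)** distinct points satisfy $|\theta-\theta'|\ge K^{-s}$;
- **(R3)** every convex subset of $\mathbb R^D$ of volume at most $K^{-1-\eta}$ contains at most $s$ points of $S$.

Let $\mathcal G_{\eta,s}$ consist of the probability measures $\sum_jw_j\delta_{\theta_j}$ such that, for every $K\ge s$, we have $w_K\le e^{-K/s}$ and $\{\theta_j:j\le K\}$ is $(K,\eta,s)$-regular. These classes increase with $s$. Their union contains every finitely supported measure and, by Lemma 4, almost every Dirichlet process draw.

**Theorem C (inverse bounds).** *There are $K_0,\varepsilon_0>0$, depending only on $d,\eta,s$, with the following properties.*

*(a) If $K\ge K_0$ and each of the probability measures $G,G'$ is supported on a $(K,\eta,s)$-regular set, then*
$$W_1(G,G')\le\exp\{K^{1/d+(3D+4)\eta}\}\,\|F_G-F_{G'}\|_\infty .$$

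*(b) If $G,G'\in\mathcal G_{\eta,s}$ and $\|F_G-F_{G'}\|_\infty\le\varepsilon\le\varepsilon_0$, then*
$$W_1(G,G')\le\begin{cases}\varepsilon\exp\{(\log\frac1\varepsilon)^{1/d+(3D+5)\eta}\},&d\ge2,\\ \exp\{-(\log\frac1\varepsilon)^{1-11\eta}\},&d=1.\end{cases}$$

Since $\|F_G-F_{G'}\|_\infty\le\|p_G-p_{G'}\|_1$, these are also $L^1$ inverse bounds. They have two frequentist consequences.

- For $\eta$ small in terms of $\delta$, a minimum-distance estimator attains $r_n(\delta)$ *uniformly* over $\mathcal G_{\eta,s}$.
- A mixture of $K$ Gaussians with random means and covariances can be learned to $W_1$-accuracy $\varepsilon$ from $\exp(K^{1/d+o(1)})\varepsilon^{-2}$ samples. The worst case needs $e^{\Omega(K)}$ samples [9]. Lower bounds for random means go back to [10].

Finally, the nearly parametric rate also holds in the model of [3].

**Theorem D (shared covariance).** *Let $d\ge2$. Let $G=P\otimes\delta_\Sigma$, where $P$ is a Dirichlet process on the means whose base measure has a bounded, compactly supported density. Let $\Sigma$ be independent of $P$, with any prior on positive definite matrices. Then both parts of Theorem A hold.*

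**Scope.** Non-identifiability makes an exceptional set in Theorem A(i) unavoidable. The theorem does not describe the posterior at a prescribed point of that null set, such as a given finite mixture. For $d=1$, I do not determine whether a polynomial rate holds. The dimension is fixed throughout, and no claim is made about computation.

**Idea of the proof.** A Dirichlet process has only $K\asymp\log n$ atoms of weight above $1/n$. So for $d\ge2$ it suffices to invert a $K$-component mixture with a loss of $e^{o(K)}$. We continue the density to complex points of size $T\approx K^{1/(2d)}$, at a cost of about $e^{T^2}$. Near a suitable such point one component dominates. The others are much smaller or oscillate rapidly against it, except for those in a convex parameter set of volume about $T^{-2d}$. By (R3) there are boundedly many exceptions, and a differential operator removes them.

## 2. Preliminaries

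In Sections 2–4 and 7, $K$ is large in terms of $d,\eta,s$. Constants $C,c>0$ depend only on $d,\eta,s$, and $C_k$ may also depend on $k$. Put
$$\Lambda=K^\eta,\qquad T=(K\Lambda^{3D+2})^{1/(2d)},\qquad\rho=K^{-s-3}.$$
Then $T\le K$ and $\rho T^2\le1$. For $\theta=(b,A)\in\mathbb R^D$ and $x\in\mathbb C^d$, let
$$q_\theta(x)=b^\top x-\tfrac12x^\top Ax .$$
This is linear in $\theta$. On $\Theta$ we have $f_\theta=Z_\theta e^{q_\theta}$, where $Z_\theta=(2\pi)^{-d/2}(\det A)^{1/2}e^{-\mu^\top A\mu/2}$.

The region defined by (R1) is convex, because $\|A\|$, $b^\top A^{-1}b$ and $\|A^{-1}\|$ are convex functions. On this region $|b|\le\Lambda$, $|\theta|\le C\Lambda$ and $Z_\theta\ge e^{-C\Lambda}$. The functions $\mu,\Sigma,\log Z_\theta$ and their gradients are bounded there by $K^C$.

### Blocks

Let $S,S'$ be $(K,\eta,s)$-regular, and let $\nu\ne0$ be a signed measure on $S\cup S'$. Write
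$$h=p_\nu=\sum_\theta c_\theta e^{q_\theta},\qquad c_\theta=Z_\theta\,\nu\{\theta\}.$$
By (R2), each atom of $\nu$ has at most one other atom within distance $\rho$. So the atoms split into *blocks*: pairs at distance at most $\rho$, and singletons. Points of different blocks are more than $\rho$ apart.

Label a pair $B=\{\theta_B,\theta_B'\}$ so that $|c_{\theta_B}|\ge|c_{\theta'_B}|$, and put
$$m_B=|c_{\theta_B}+c_{\theta_B'}|+|c_{\theta'_B}|\,|\theta_B-\theta_B'|.$$
For a singleton $B=\{\theta_B\}$ put $m_B=|c_{\theta_B}|$. Let $m=\sum_Bm_B$, and let $[B]$ be the convex hull of $B$. For any function $U$ with values in a normed space,
$$\Big\|\sum_{\theta\in B}c_\theta U(\theta)\Big\|\le m_B\max\big\{\|U(\theta_B)\|,\ \mathrm{Lip}(U|_{[B]})\big\}.\tag{1}$$

Let $\|\nu\|_*$ be the supremum of $\int\varphi\,d\nu$ over all $\varphi$ that are 1-Lipschitz for the ground metric and vanish at $(\mu,\Sigma)=(0,I)$. By duality, $W_1(G,G')=\|G-G'\|_*$. Apply (1) to $U=\varphi/Z$ and to $U(\theta)=e^{q_\theta(\cdot+iy)}\in L^1(\mathbb R^d)$. Since $|e^{q_\theta(t+iy)}|=e^{q_\theta(t)+y^\top Ay/2}$, we obtain
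$$\|\nu\|_*\le e^{C\Lambda}m,\qquad\|h(\cdot+iy)\|_1\le e^{C\Lambda(1+|y|^2)}m\quad(y\in\mathbb R^d).\tag{2}$$

### Analytic continuation

**Lemma 1.** *Let $h$ be entire on $\mathbb C^d$, with $N(R):=\sup_{|y|\le R}\|h(\cdot+iy)\|_1<\infty$ for all $R$. Let $F$ be its distribution function on $\mathbb R^d$. Then*
$$\sup_{|\operatorname{Im}x|\le R}|h(x)|\le\|F\|_\infty^{1/2}\,N(2R+2\sqrt d)^{1/2}.$$

*Proof.* The formula $F(x)=\int_{(-\infty,0]^d}h(x+t)\,dt$ extends $F$ to an entire function with $|F(x)|\le N(|\operatorname{Im}x|)$. For real $t,y$, apply the three-lines theorem to $z\mapsto F(t+zy)$ on $0\le\operatorname{Im}z\le2$. It gives $|F(t+iy)|\le\|F\|_\infty^{1/2}N(2|y|)^{1/2}$. Now use $h=\partial_1\cdots\partial_dF$ and Cauchy's estimate on a unit polydisc. ∎

### Removing boundedly many components

Call a polynomial *tame* if its degree is at most $C$ and its coefficients are bounded by $K^C$. Call a differential operator in $x$ *tame* if its order is at most $C$ and its coefficients are tame polynomials. Differential operators were used to eliminate Gaussian components by Liu and Moitra [11].

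**Lemma 2.** *Let $r\le4s$ and $\rho\le|\vartheta_j|\le K$ for $1\le j\le r$.*

*(a) There is a tame $L$ with $L1=1$ and $Le^{q_{\vartheta_j}}=0$ for $1\le j\le r$.*

*(b) If also $0<|\vartheta_0|\le1$, there is a tame $L$ with $L1=|\vartheta_0|$ and $Le^{q_{\vartheta_j}}=0$ for $0\le j\le r$.*

*Proof.* Fix $\vartheta$ with $\rho\le|\vartheta|\le K$, and an integer $1\le k\le C$. We first construct a tame $M$ such that $M1=1$ and $M(Pe^{q_\vartheta})=0$ for every polynomial $P$ of degree less than $k$.

Choose $l$ so that the affine function $\ell=\partial_lq_\vartheta$ has a coefficient of modulus at least $c|\vartheta|$. Let $\mathcal D=\partial_l-\ell$. Then $\mathcal D(Pe^{q_\vartheta})=(\partial_lP)e^{q_\vartheta}$, so $\mathcal D^k$ annihilates the required functions.

The polynomial $\mathcal D^k1$ equals $(-\ell)^k$ plus a fixed linear combination of the terms $(\partial_l\ell)^j\ell^{k-2j}$ with $j\ge1$. Let $\lambda$ be the largest modulus of a linear coefficient of $\ell$. Then $\mathcal D^k1$ has a degree-$k$ coefficient of modulus $\lambda^k$, and its constant term is $(-\ell(0))^k+O(\lambda K^k)$.

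If $\lambda\ge(\rho/K)^{k+1}$, the former is at least $K^{-C}$. Otherwise $|\ell(0)|\ge c\rho$, and the latter has modulus at least $(c\rho)^k/2$. In either case $a:=\partial^\gamma(\mathcal D^k1)(0)$ satisfies $|a|\ge K^{-C}$ for some $|\gamma|\le k$.

The operator $\mathcal E=\prod_{j=1}^k(1-j^{-1}x^\top\nabla)$ maps each polynomial of degree at most $k$ to its constant term. So $M=a^{-1}\mathcal E\partial^\gamma\mathcal D^k$ has the required properties.

For (a), compose such operators for $\vartheta_1,\dots,\vartheta_r$. At step $j$, take $k$ larger than the degree of the polynomial factor that the earlier operators put in front of $e^{q_{\vartheta_j}}$.

For (b), start with the construction for $\vartheta_0$ and $k=1$. Here $\mathcal D1=-\ell$, so we can take $|a|\ge c|\vartheta_0|$, and $|\vartheta_0|M$ is tame. Then continue as in (a). ∎

## 3. The key estimate

Define a region $\Omega$ and a scale $T_*$ as follows.

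- For $d\ge2$, let $\Omega=\{x\in\mathbb C^d:|x|\le11T\}$ and $T_*=T^2$.
- For $d=1$, let $\Omega$ be the closed unit neighbourhood of the segment $(1+i)[0,3T]$, and let $T_*=T$.

In both cases
$$|\operatorname{Re}q_\theta(x)|\le C|\theta|T_*\qquad(x\in\Omega,\ \theta\in\mathbb R^D).\tag{3}$$
For $d=1$ this holds because $(1+i)^2$ is purely imaginary.

**Proposition 3.** $\ m\le e^{C\Lambda T_*}\sup_\Omega|h|$.

*Proof.* **Step 1: a dominant block.** For $d\ge2$, let $z=(z_1,z_2,z_3)\in\mathbb R^d\times\mathbb R^d\times\mathbb R$ range over
$$Q=\{|z_1|\le T/4,\ |z_2|\le T/4,\ |z_3|\le\sqrt T\}.$$
Put $u=e_1+z_1/T$, $v=e_2+z_2/T$ and $\tau=z_3/\sqrt T$. For $d=1$, fix $u=1$ and $v=0$, and keep only the variable $z_3$. Define
$$x(z)=T\big((1+i)e^\tau u+(1-i)e^{-\tau}v\big).$$
The unit polydisc about $x(z)$ lies in $\Omega$. Direct expansion gives
$$\begin{aligned}Y_\theta(z):=\operatorname{Re}q_\theta(x(z))&=-2T^2u^\top Av+Tb^\top(e^\tau u+e^{-\tau}v),\\ \operatorname{Im}q_\theta(x(z))&=-T^2(e^{2\tau}u^\top Au-e^{-2\tau}v^\top Av)+Tb^\top(e^\tau u-e^{-\tau}v).\end{aligned}\tag{4}$$
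The point of this parametrization is that the $A$-term of $Y_\theta$ does not depend on $\tau$. We have
$$\nabla Y_\theta=\big(-2TAv+e^\tau b,\ \ -2TAu+e^{-\tau}b,\ \ \sqrt T\,b^\top(e^\tau u-e^{-\tau}v)\big),\tag{5}$$
where only the last component is present if $d=1$. The Hessian of $Y_\theta$ has norm at most $C|\theta|$ on $Q$.

For each block put
$$\Psi_B(z)=\log m_B+Y_{\theta_B}(z)-\Lambda^2|z|^2 .$$
Its Hessian has norm at most $3\Lambda^2$. Let $(B_0,z^0)$ maximize $\Psi_B(z)$ over all blocks and all $z\in Q$. Write $\Psi_*$ for the maximum and $\theta_0=\theta_{B_0}$.

Shrinking one of $z_1^0,z_2^0,z_3^0$ towards zero cannot increase $\Psi_{B_0}$. By (5), this forces $|z_1^0|,|z_2^0|\le CT/\Lambda$ and $|z_3^0|\le C\sqrt T/\Lambda$. Hence $Q$ contains the ball of radius 2 about $z^0$, and $\nabla\Psi_{B_0}(z^0)=0$. From now on $u,v,\tau$ denote their values at $z^0$.

For $|t|\le1$ let $z(t)=z^0+(0,0,t/\Lambda)$ and $x_t=x(z(t))$. Then $\Psi_{B_0}(z(t))\ge\Psi_*-3/2$. With $\phi_B(t)=q_{\theta_B-\theta_0}(x_t)$, it follows that
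$$m_B|e^{\phi_B(t)}|\le5m_{B_0}e^{\Psi_B(z(t))-\Psi_*}\le5m_{B_0}.\tag{6}$$

**Step 2: few blocks are near the dominant one.** For $\vartheta=(\beta,\Delta)\in\mathbb R^D$ define the linear maps $g(\vartheta)=\nabla Y_\vartheta(z^0)$ and
$$\omega(\vartheta)=\operatorname{Im}\frac{d}{dt}q_\vartheta(x_t)\Big|_{t=0}=\frac{-2T^2(e^{2\tau}u^\top\Delta u+e^{-2\tau}v^\top\Delta v)+T\beta^\top(e^\tau u+e^{-\tau}v)}{\Lambda\sqrt T}.\tag{7}$$
Call $B$ *near* if $\theta_B-\theta_0$ belongs to the convex set
$$\mathcal C=\{\vartheta:\ |\vartheta|\le\Lambda^2,\ |g(\vartheta)|\le\Lambda^3,\ |\omega(\vartheta)|\le\Lambda^2\},$$
and *far* otherwise. The first of these three conditions holds for every block. When $d\ge2$, the first two conditions and (5) imply
$$|\Delta u|+|\Delta v|\le C\Lambda^3/T.\tag{8}$$

To bound the volume of $\mathcal C$, use the coordinates $\beta^\top y$ and $y^\top\Delta y'$, where $y,y'$ run through the basis $u,v,e_3,\dots,e_d$ (only $u$ if $d=1$). The Jacobian is bounded above and below. On $\mathcal C$:

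- by (8), the $2d-2$ entries of $\Delta$ that involve $u$ or $v$, other than $u^\top\Delta u$, are $O(\Lambda^3T^{-1})$;
- by (5), given $\beta^\top v$, the coordinate $\beta^\top u$ lies in an interval of length $O(\Lambda^3T^{-1/2})$;
- by (7), given all other coordinates, $u^\top\Delta u$ lies in an interval of length $O(\Lambda^3T^{-3/2})$;
- the remaining coordinates are $O(\Lambda^2)$.

Thus
$$\operatorname{vol}\mathcal C\le C\Lambda^{3D}T^{-2d}=CK^{-1}\Lambda^{-2}\le K^{-1-\eta}.$$
By (R3), there are at most $2s$ near blocks.

**Step 3: far blocks are negligible.** Fix $\chi\in C_c^\infty(-1,1)$ with integral 1. For a tame operator $L$, put
$$U(\theta)=\int\chi(t)\,(Le^{q_{\theta-\theta_0}})(x_t)\,dt .$$
We claim that for every far block $B$ and every $k$,
$$\Big|\sum_{\theta\in B}c_\theta U(\theta)\Big|\le C_kK^C\Lambda^{-k}m_{B_0},\tag{9}$$
where the exponent $C$ does not depend on $k$.

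For $\theta\in[B]$, the value $U(\theta)$ and each of its first partial derivatives have the form
$$I=\int\chi(t)a(t)e^{\phi_B(t)}\,dt,\qquad a(t)=P(x_t)e^{q_{\theta-\theta_B}(x_t)},$$
with $P$ tame. The coordinates of $x_t$ are combinations of $e^{\pm t/(\Lambda\sqrt T)}$ with coefficients $O(T)$, and $\rho T^2\le1$. Hence $\|a\|_{C^k}\le C_kK^C$. By (1), it suffices to bound $m_B|I|$. Write $g,\omega$ for the values of the linear maps at $\theta_B-\theta_0=(\beta,\Delta)$. Note that $g=\nabla\Psi_B(z^0)$.

*Case $|g|>\Lambda^3$.* Move from $z(t)$ a unit distance in the direction of $g$. Along this segment the directional derivative of $\Psi_B$ is at least $\Lambda^3-6\Lambda^2$. Since $\Psi_B\le\Psi_*$, we get $\Psi_B(z(t))\le\Psi_*-\Lambda^3/2$. Now (6) gives (9).

*Case $|g|\le\Lambda^3$ and $|\omega|>\Lambda^2$.* For $j\ge2$, (4) gives
$$|\phi_B^{(j)}(t)|\le\frac{C_j}{\Lambda^2T}\Big(T^2\big(|u^\top\Delta u|+|v^\top\Delta v|\big)+T\Lambda\Big)\le C_j\frac{|\omega|}{\Lambda}.$$
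For $d\ge2$ the last inequality follows from (8). For $d=1$ it follows from $T^2|\Delta|\le C(\Lambda\sqrt T|\omega|+T\Lambda)$, a consequence of (7).

Hence $|\phi_B'|\ge|\omega|/2$ on $[-1,1]$, and $\|1/\phi_B'\|_{C^k}\le C_k/|\omega|$. Integrate by parts $k$ times, using $e^{\phi_B}=(e^{\phi_B})'/\phi_B'$. This gives
$$|I|\le C_kK^C|\omega|^{-k}\sup_{|t|\le1}|e^{\phi_B(t)}|.$$
Again (6) gives (9).

**Step 4: isolating the dominant block.** We choose $L$ so that $U$ vanishes on all near blocks other than $B_0$, and
$$\Big|\sum_{\theta\in B_0}c_\theta U(\theta)\Big|\ge K^{-C}m_{B_0}.\tag{10}$$
Apply Lemma 2(a) to the differences $\theta-\theta_0$, where $\theta$ runs through the other near blocks. Then $U(\theta_0)=1$, which proves (10) if $B_0$ is a singleton.

Otherwise let $B_0=\{\theta_0,\theta_0'\}$, with coefficients $c_0,c_0'$, and put $\vartheta_0=\theta_0'-\theta_0$. Since $\rho T^2\le1$, we have $|U(\theta_0')-1|\le K^{C_1}|\vartheta_0|$ for a constant $C_1$. There are two cases.

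- If $K^{C_1}|c_0'||\vartheta_0|\le|c_0+c_0'|/2$, the sum in (10) has modulus at least $|c_0+c_0'|/2\ge m_{B_0}/4$.
- Otherwise, use the operator of Lemma 2(b) instead. The sum in (10) then equals $c_0|\vartheta_0|$. Its modulus is at least $|c_0'||\vartheta_0|\ge m_{B_0}/(1+2K^{C_1})$.

There are at most $2K$ blocks. Taking $k$ large in (9), we conclude that
$$\tfrac12K^{-C}m_{B_0}\le\Big|\sum_\theta c_\theta U(\theta)\Big|=\Big|\int\chi(t)\,L(e^{-q_{\theta_0}}h)(x_t)\,dt\Big|\le e^{C\Lambda T_*}\sup_\Omega|h|.$$
The last step uses Cauchy's estimates and (3). Finally, (3) and (6) give $m_B\le e^{C\Lambda T_*}m_{B_0}$ for every $B$. Summing over $B$ completes the proof. ∎

## 4. Inverse bounds and posterior contraction

### Proof of Theorem C

(a) Proposition 3, Lemma 1 and (2) give $m\le e^{C\Lambda T^2}\|F_\nu\|_\infty^{1/2}m^{1/2}$. Solving for $m$ and using (2) again, we obtain for every signed measure $\nu$ on $S\cup S'$
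$$\|\nu\|_*\le e^{C\Lambda T^2}\|F_\nu\|_\infty\le\exp\{K^{1/d+(3D+4)\eta}\}\|F_\nu\|_\infty.\tag{11}$$

(b) Write $G-G'=\nu+\nu'$, where $\nu$ collects the first $K$ atoms of both measures. The $j$th atom satisfies $|\mu_j|+\|\Sigma_j\|\le j^C$ for $j>K$, so
$$\|\nu'\|_*+\|F_{\nu'}\|_\infty\le e^{-K/(2s)}.$$
For $d\ge2$, take $K=\lceil2s\log(1/\varepsilon)\rceil$. Then $\|\nu'\|_*\le\varepsilon$ and $\|F_\nu\|_\infty\le2\varepsilon$, and (11) gives the claim.

For $d=1$ the loss in (11) is too large for this truncation. We instead continue the whole series to $\Omega$ and truncate there. Here $D=2$, $\eta\le1/12$ and $T=K^{1/2+4\eta}$. For $R\ge1$,
$$\sum_jw_j\exp\{\max(j,s)^\eta R^2/2\}\le\exp(CR^{2/(1-\eta)}).$$
Thus $p_G-p_{G'}$ is entire and Lemma 1 applies to it. Since $T^{2/(1-\eta)}\le K^{1+10\eta}$,
$$\sup_\Omega|p_G-p_{G'}|\le\varepsilon^{1/2}\exp(CK^{1+10\eta}).$$
Take $K=\lfloor(\log\frac1\varepsilon)^{1/(1+11\eta)}\rfloor$, so that the right side is at most $e^{-K}$.

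For $j>K$, (3) gives $\sup_\Omega|f_{\theta_j}|\le\exp(Cj^\eta T)\le\exp(Cj^{1/2+5\eta})$, and $1/2+5\eta<1$. Hence $\sup_\Omega|p_{\nu'}|\le e^{-K/(2s)}$, and so $\sup_\Omega|p_\nu|\le2e^{-K/(2s)}$.

Since $\Lambda T_*=K^{1/2+5\eta}=o(K)$, Proposition 3 and (2) yield $W_1(G,G')\le e^{-K/(4s)}$. The claim follows because $1/(1+11\eta)>1-11\eta$. ∎

### Dirichlet process draws are regular

**Lemma 4.** *Let $\sigma=0$ and assume (H). For each $\eta$, almost surely the stick-breaking representation of $G$ satisfies the conditions of $\mathcal G_{\eta,s}$ for some $s$.*

*Proof.* The conditions weaken as $s$ grows. So it suffices to verify each of them for some $s$ and all large $K$.

The weight condition follows from $K^{-1}\sum_{l<K}\log(1-V_l)\to-1/\alpha$. Condition (R1) follows from the moment assumptions and Borel–Cantelli. Two of the first $K$ atoms lie within $K^{-2}$ of each other with probability $O(K^{2-2D})$. This is summable, which gives (R2).

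For (R3), suppose $s$ atoms have a convex hull of volume at most $y$. Choose $D+1$ of them spanning a simplex of maximal volume; it is almost surely nondegenerate. All barycentric coordinates of the other atoms have modulus at most 1. So those atoms lie in a set of volume $O(y)$ determined by the chosen ones. The event therefore has probability $O(y^{s-D-1})$.

By a union bound, (R3) fails with probability $O(K^{s-(1+\eta)(s-D-1)})$. This is summable when $s$ is large. ∎

### Proof of Theorem A(i)

Let $\mathbb F_n$ be the empirical distribution function, and put $\varepsilon_n=n^{-1/2}\log n$. The Vapnik–Chervonenkis inequality gives, for every $G$,
$$P_G^n(\|\mathbb F_n-F_G\|_\infty>\varepsilon_n)\le8(n+1)^de^{-(\log n)^2/32}.\tag{12}$$
Given $\delta$, choose $\eta$ so small that, for each $s$, the bound of Theorem C(b) at $\varepsilon=3\varepsilon_n$ is eventually at most $r_n(\delta)$.

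We argue as in Doob's consistency theorem, under the joint law of $G_0\sim\Pi$ and the data. Let $\mathcal F_n=\sigma(X_1,\dots,X_n)$. Let $s_0$ be the least $s$ given by Lemma 4 for $G_0$. Let $J_n$ be the indicator of $\{\|\mathbb F_n-F_{G_0}\|_\infty>\varepsilon_n\}$.

By (12), $J_n\to0$ almost surely. Dominated convergence for conditional expectations along a filtration [12] then gives $\mathbb E[J_n\mid\mathcal F_n]\to0$ almost surely.

On $\{s_0\le s\}$ and for large $n$, every $G\in\mathcal G_{\eta,s}$ with $\|\mathbb F_n-F_G\|_\infty\le\varepsilon_n$ satisfies $W_1(G,G_0)\le r_n(\delta)$. The posterior is the conditional law of $G_0$ given $\mathcal F_n$. Therefore, on this event and for large $n$,
$$\Pi\big(W_1(G,G_0)>r_n(\delta)\mid X_1,\dots,X_n\big)\le\mathbb P(s_0>s\mid\mathcal F_n)+\mathbb E[J_n\mid\mathcal F_n].$$
The right side converges almost surely to $\mathbb P(s_0>s\mid\mathcal F_\infty)$, which decreases to zero almost surely as $s\to\infty$. Apply Fubini's theorem and let $\delta$ run through the rationals. ∎

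The proof used only Lemma 4. So part (i) holds for every prior with i.i.d. atoms satisfying (H) and exponentially decaying weights. In particular, $\alpha$ may have a hyperprior.

For the uniform frequentist statement, fix a countable subset of $\mathcal G_{\eta,s}$ that is dense for $\|F_G-F_{G'}\|_\infty$. Let $\hat G_n$ be its first element with $\|F_{\hat G_n}-\mathbb F_n\|_\infty\le2\varepsilon_n$, if one exists. By (12) and Theorem C(b),
$$\sup_{G_0\in\mathcal G_{\eta,s}}P_{G_0}^n\big(W_1(\hat G_n,G_0)>r_n(\delta)\big)\to0 .$$

## 5. The lower bound

We use Hermite moment matching, as in [13]. Fix a closed ball $\mathcal V\subset\Theta$ with $H(\mathcal V)>0$. Take it so small that, after standardizing any one Gaussian in $\mathcal V$, every other one has $|\mu|\le1$ and $\|\Sigma-I\|\le1/8$.

**Lemma 5.** *Let $\theta_1,\dots,\theta_k\in\mathcal V$, and let $p\ge1$ be an integer with $p^d<k$. There is $a\in\mathbb R^k$ with $\sum_j|a_j|=1$, $\sum_ja_j=0$ and*
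$$\int\frac{(\sum_ja_jf_{\theta_j})^2}{f_{\theta_1}}\le C4^{-p}.$$

*Proof.* Assume that $f_{\theta_1}$ is standard normal. Let $h_\gamma(\mu,\Sigma)$ be the mean of the orthonormal Hermite polynomial of index $\gamma$ under $N(\mu,\Sigma)$. The generating function is
$$\sum_\gamma h_\gamma(\mu,\Sigma)\frac{z^\gamma}{\sqrt{\gamma!}}=\exp\{\mu^\top z+\tfrac12z^\top(\Sigma-I)z\}.$$
Hence $2^{|\gamma|}h_\gamma(\mu,\Sigma)=h_\gamma(2\mu,4\Sigma-3I)$. The eigenvalues of $4\Sigma-3I$ lie in $[1/2,3/2]$, so Parseval's identity gives $\sum_\gamma4^{|\gamma|}h_\gamma(\mu,\Sigma)^2\le C$.

There are at most $p^d$ indices with $|\gamma|<p$. So we can choose $a$ with $\sum_j|a_j|=1$ and $\sum_ja_jh_\gamma(\mu_j,\Sigma_j)=0$ for all of them, including $\gamma=0$. Parseval's identity and the triangle inequality finish the proof. ∎

### Proof of Theorem A(ii)

Condition on the atoms. By dominated convergence, it suffices to treat almost every fixed atom sequence.

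Let $K=\lfloor(\alpha/20)\log n\rfloor$. For large $n$, the first $K$ atoms are $K^{-2}$-separated, and at least $H(\mathcal V)K/2$ of them lie in $\mathcal V$. Let $j_1$ be the first index with $\theta_{j_1}\in\mathcal V$. Lemma 5, with reference atom $\theta_{j_1}$, gives a vector $a$ supported on these atoms, with $p\asymp(\log n)^{1/d}$.

Choose $c>0$ so small that $t=n^{-1/2}\exp\{2c(\log n)^{1/d}\}$ satisfies $t\le n^{-1/3}$ and $nt^24^{-p}\to0$. This $c$ depends only on $\alpha,d,H(\mathcal V)$. Fix $M\in\mathbb N$ and put
$$G_l=G_0+lt\sum_ja_j\delta_{\theta_j},\qquad1\le l\le M.$$

*The prior barely changes under this shift.* Let $R_j=1-\sum_{j'\le j}w_{j'}$. The vector $(w_1,\dots,w_K)$ has density $\alpha^KR_K^{\alpha-1}/\prod_{j<K}R_j$. With probability tending to 1, all $w_j,R_j$ with $j\le K$ exceed $n^{-1/10}$. On that event the shift keeps the weights positive and changes the density by a factor $1+O(Kn^{-1/5})$. The conditional law of the later weights depends only on $R_K$, which is unchanged. So the laws of $G_l$ and $G_0$ differ by $o(1)$ in total variation.

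*The data barely change.* Since $p_{G_0}\ge w_{j_1}f_{\theta_{j_1}}$,
$$\chi^2(p_{G_l},p_{G_0})\le CM^2t^24^{-p}/w_{j_1}=o(1/n)\quad\text{almost surely.}$$

Put $r=n^{-1/2}\exp\{c(\log n)^{1/d}\}$. The two observations show that, with data drawn from $p_{G_0}$,
$$\mathbb P(W_1(\hat G_n,G_l)\le r)=\mathbb P(W_1(\hat G_n,G_0)\le r)+o(1).$$
Some $|a_j|$ is at least $1/K$. Testing against a Lipschitz bump at that atom gives $W_1(G_l,G_{l'})\ge c'tK^{-3}>2r$ for $l\ne l'$. So the $M$ events on the left are disjoint, and
$$\limsup_n\mathbb P(W_1(\hat G_n,G_0)\le r)\le1/M.$$
Let $M\to\infty$. ∎

Lemma 5 also shows that the exponent $1/d$ in Theorem C(a) is optimal. Take $K$ random points of $\mathcal V$, and let $G,G'$ be the normalized positive and negative parts of $\sum_j a_j\delta_{\theta_j}$.

## 6. Pitman–Yor mixtures

We construct an exact linear relation among the components whose coefficients decay faster than every power. We then show that Pitman–Yor weights can absorb it. The relation is a heat-equation analogue of Wolff's null series [14]. The heat equation is also the source of non-identifiability in [7, 8].

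**Lemma 6.** *Let $H$ be as in Theorem B. For almost every atom sequence there is a real sequence $a\ne0$ with $|a_j|=O(e^{-c(\log j)^2})$ for some $c>0$, and $\sum_ja_jf_{\theta_j}=0$. In particular $\sum_ja_j=0$.*

*Proof.* In this proof we use the Euclidean coordinates $\theta=(\mu,\Sigma)$. Let the density of $H$ be bounded below on $B(\theta_*,4r_0)\subset\Theta$, with $r_0\le1$.

For a unit vector $e$, the function $u(y,z)=f_{(\mu+ye,\Sigma+zee^\top)}(x)$ solves $\mathcal Lu=0$, where $\mathcal L=\partial_z-\frac12\partial_y^2$. There is $\kappa\in C_c^\infty((-1,1)^2)$ with $u(0,0)=\int u\kappa$ for every solution on $(-1,1)^2$. Indeed, take $\kappa=\delta_0-\mathcal L^*(\chi E)$. Here $E$ is a fundamental solution of $\mathcal L^*$, smooth away from the origin, and $\chi$ is a cutoff equal to 1 near the origin.

Rescale by $(y,z)\mapsto(ry,r^2z)$, apply the identity to $\partial_yu$ and $\partial_zu$, and integrate by parts. The directions $(e,0)$ and $(0,ee^\top)$ span the parameter space. So every first partial derivative of $\theta\mapsto f_\theta$ is a signed mixture, of total variation at most $Cr^{-2}$, of Gaussians with parameters within $2r$ of $\theta$.

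Integrating along a segment gives, for $\theta,\theta'\in B(\theta_*,2r_0)$ and $r<r_0$,
$$f_\theta-f_{\theta'}=p_\lambda,\qquad\|\lambda\|_{TV}\le Cr^{-2}|\theta-\theta'|.\tag{13}$$
The signed measure $\lambda$ is supported within $2r$ of $[\theta,\theta']$ and depends measurably on $\theta,\theta'$.

Let $I_k=\{2^k,\dots,2^{k+1}-1\}$ and $\xi_k=2^{-k/(2D)}$. By Borel–Cantelli, almost surely for all large $k$, every point of $B(\theta_*,2r_0)$ is within $\xi_k$ of an atom indexed by $I_k$. Choose $\theta_{j_0}\in B(\theta_*,r_0)$. Then choose $k_1$ so large that this net property holds for all $k\ge k_1$, that $2^{k_1}>j_0$, and that $\sum_{k\ge k_1}(\xi_k+2k^{-2})<r_0$.

Start with $\lambda_{k_1}=\delta_{\theta_{j_0}}$. Given $\lambda_k$, move its mass to the nearest atoms indexed by $I_k$, and call the resulting masses $a_j$, $j\in I_k$. Represent the error by (13) with $r=k^{-2}$. This gives
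$$p_{\lambda_k}=\sum_{j\in I_k}a_jf_{\theta_j}+p_{\lambda_{k+1}},\qquad\sum_{j\in I_k}|a_j|\le\|\lambda_k\|_{TV},\qquad\|\lambda_{k+1}\|_{TV}\le Ck^4\xi_k\|\lambda_k\|_{TV}.$$
All supports stay in $B(\theta_*,2r_0)$, and $\|\lambda_k\|_{TV}=O(2^{-ck^2})$. Set $a_{j_0}=-1$, and set the remaining $a_j$ with $j<2^{k_1}$ to zero. ∎

**Lemma 7.** *Let $w$ be the Pitman–Yor weights with $0<\sigma<1$. Suppose that $\sum_ja_j=0$ and $a_j=O(j^{-k})$ for every $k$. Then the law of $w+ta$ converges in total variation to the law of $w$ as $t\to0$.*

*Proof.* Let $R_j=\prod_{l\le j}(1-V_l)$. The independent variables $-\log(1-V_l)$ have mean $O(1/l)$ and variance $O(1/l^2)$. Hence, for a constant $C_0$,
$$\inf_{j\ge1}j^{C_0}R_{j-1}>0\quad\text{almost surely.}\tag{14}$$

Put $\kappa_0=\min(1-\sigma,\alpha+\sigma)$. The density $g_j$ of $V_j$ satisfies $g_j(y)\le Cj[y(1-y)]^{\kappa_0-1}$ and $|g_j'(y)|\le Cj^2[y(1-y)]^{-2}$. Let $\varepsilon=|\varepsilon_1|+|\varepsilon_2|$. Use the first bound within $\varepsilon^{1/3}$ of the endpoints and the second elsewhere. This gives
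$$d_{TV}\big(V_j,\ (1+\varepsilon_1)V_j+\varepsilon_2\big)\le Cj^2\varepsilon^{\kappa_0/3}.\tag{15}$$

We couple two copies $w,w'$ of the weights one step at a time. Suppose $w_l'=w_l+ta_l$ for all $l<j$. Then $R_{j-1}'=R_{j-1}+t\bar a_j$, where $\bar a_j=\sum_{l\ge j}a_l$. The identity $w_j'=w_j+ta_j$ is equivalent to
$$V_j=(1+t\bar a_j/R_{j-1})V_j'-ta_j/R_{j-1}.$$
Use a maximal coupling for this event. After the first failure, continue independently.

Fix $\xi>0$. By (15) and the decay of $a$, the probability that the first failure occurs at step $j$ while $R_{j-1}\ge\xi j^{-C_0}$ is at most $C_\xi|t|^{\kappa_0/3}j^{-2}$. Thus
$$\mathbb P(w'\ne w+ta)\le C_\xi|t|^{\kappa_0/3}+\mathbb P\big(\inf_jj^{C_0}R_{j-1}<\xi\big).$$
Let $t\to0$ and then $\xi\to0$, using (14). ∎

### Proof of Theorem B

Let $\mathcal A$ be a Borel set with $\Pi(\mathcal A)>0$. By Fubini's theorem, there is a sequence of distinct atoms satisfying Lemma 6 for which
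$$\mathcal A'=\Big\{w:\sum_jw_j\delta_{\theta_j}\in\mathcal A\Big\}$$
has positive probability. Approximate the indicator of $\mathcal A'$, in $L^1$ of the law of $w$, by a continuous function $\mathbb R^{\mathbb N}\to[0,1]$. Lemma 7 then shows that
$$\mathbb P(w\in\mathcal A',\ w+ta\in\mathcal A')\to\mathbb P(w\in\mathcal A')>0\qquad(t\to0).$$
So $\mathcal A$ contains two different mixing measures with the same density.

The set of $G_0$ at which a given procedure is consistent is Borel. The map $G\mapsto p_G$ is injective on it, because the law of the data depends only on $p_{G_0}$. This set is therefore $\Pi$-null. ∎

## 7. Shared covariance: proof of Theorem D

Section 5 applies unchanged after conditioning on $\Sigma$, with $\mathcal V$ a small ball of means. This proves the lower bound.

For the upper bound, replace $\mathcal G_{\eta,s}$ by the class defined by the following conditions:

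- $\|\Sigma\|,\|\Sigma^{-1}\|,|\mu_j|\le s$ and $w_1\ge1/s$;
- for every $K\ge s$, $w_K\le e^{-K/s}$, and the first $K$ means satisfy (R2) and (R3) in $\mathbb R^d$.

The proof of Lemma 4 shows that almost every draw lies in such a class. Let $\nu$ be the difference of the first $K$ atoms of two members, with covariances $\Sigma,\Sigma'$. Put $\varepsilon=\|F_\nu\|_\infty$, and redefine $T=(K\Lambda^{d+2})^{1/d}$. It suffices to prove
$$\|\nu\|_*\le\varepsilon\,e^{CT\log T}.\tag{16}$$
This replaces (11), and the argument of Section 4 for $d\ge2$ then applies.

Let $\Delta=\Sigma'-\Sigma$. After exchanging the two measures if necessary, there is a unit vector $e$ with $e^\top\Delta e=\|\Delta\|$. Define
$$h(x)=e^{-x^\top\Sigma x/2}\int e^{x^\top y}p_\nu(y)\,dy=\sum_{j\le K}w_je^{\mu_j^\top x}-\sum_{j\le K}w_j'e^{\mu_j'^\top x+x^\top\Delta x/2}.$$
This is a sum $\sum c_\theta e^{q_\theta}$ over the points $(\mu_j,0)$ and $(\mu_j',-\Delta)$ of $\mathbb R^D$. Form blocks and $m$ as in Section 2.

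These points depend affinely on the means and covariances, so (1) gives
$$\|\nu\|_*\le Cm\le C,\qquad|p_\nu(y+iy')|\le Cm\,e^{-c|y|^2}\quad(|y'|\le2\sqrt d).$$
Lemma 1 gives $|p_\nu|\le C(\varepsilon m)^{1/2}$ on $\mathbb R^d$. Taking the geometric mean of the two bounds on $p_\nu$ and integrating,
$$\sup_{|x|\le1}|h(x)|\le C\varepsilon^{1/4}m^{3/4}.\tag{17}$$

We claim that there is $R\in[1,CT]$ with
$$R^2\|\Delta\|\le C\qquad\text{and}\qquad\sup_{|x|\le R}|h(x)|\ge e^{-CT}m.\tag{18}$$

*Case $\|\Delta\|\le T^{-2}$.* Let $B_0$ maximize $m_B$, and put $\theta_0=\theta_{B_0}$. Call $B$ near if the mean components of $\theta_B$ and $\theta_0$ are within $\Lambda/T$. By (R3), at most $2s$ blocks are near. With a smooth bump $\chi$ of integral 1 on the unit ball of $\mathbb R^d$, put
$$U(\theta)=\int\chi(\xi)(Le^{q_{\theta-\theta_0}})(iT\xi)\,d\xi .$$
On a far block, the integrands of $U$ and $\nabla U$ are plane waves of frequency at least $\Lambda$ times amplitudes of $C^k$ norm at most $C_kK^C$. Integration by parts gives (9). Step 4 of Proposition 3 then gives (18) with $R=2T$.

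*Case $\|\Delta\|>T^{-2}$.* Put $R=C_1\|\Delta\|^{-1/2}$ and $\psi(\xi)=\sum_{j\le K}w_j\exp(i\xi e^\top\mu_j)$. The triangle function has a nonnegative Fourier transform, so
$$\frac1R\int_{-R}^R\Big(1-\frac{|\xi|}R\Big)|\psi(\xi)|^2\,d\xi\ge w_1^2\ge s^{-2}.$$
The range $|\xi|\le R/(4s^2)$ contributes at most $s^{-2}/2$. Hence $|\psi(\xi)|\ge1/(2s)$ for some $\xi$ with $R/(4s^2)\le|\xi|\le R$. For $C_1$ large we have $R\ge1$ and
$$|h(i\xi e)|\ge\frac1{2s}-\exp\Big(-\frac{C_1^2}{32s^4}\Big)\ge\frac1{4s}\ge cm.$$
This proves (18).

Since $R^2\|\Delta\|\le C$, (1) also gives $\sup_{|x|\le2R}|h|\le e^{CT}m$. Apply the three-circles theorem, on complex lines through the origin, with radii $1,R,2R$. With $\lambda=\log2/\log(2R)$, (17) and (18) give
$$e^{-CT}m\le(C\varepsilon^{1/4}m^{3/4})^\lambda(e^{CT}m)^{1-\lambda}.$$
Therefore $m\le\varepsilon e^{CT\log T}$, which proves (16). ∎
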